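\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cc}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A Completely Positive Entropy Action\\ Whose Square Has Zero Sofic Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hayes proved a product formula for the outer Pinsker factors of two strongly sofic actions, and asked whether the formula can fail for a product which has microstates. We show that it can fail completely. We construct a mixing action of a finitely generated, residually finite group whose outer Pinsker factor is trivial and whose Cartesian square has sofic entropy exactly zero. We also show that strong soficity of one of the two actions is not enough. The same example shows that measure-theoretic sofic entropy can take different finite values for different sofic approximations, and that it can be finite and smaller than Rokhlin entropy. This answers two questions in a survey of Bowen. When both actions are strongly sofic, we extend the product formula to the ordinary Pinsker factor.
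\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to decide whether the Pinsker product formula for sofic groups holds whenever the product action has microstates. The \emph{Pinsker factor} of a probability measure-preserving action is its largest factor without positive entropy. For amenable groups, the Pinsker factor of a product is the product of the Pinsker factors \cite{GTW,Dan}. In particular, completely positive entropy passes to products.

Let $G$ be a sofic group with sofic approximation $\Sigma$, and let $h_\Sigma$ be the entropy of Bowen and Kerr--Li \cite{Bow,KL}. It is the exponential growth rate of the number of microstates, and it equals $-\infty$ when there are none. Here an action $G\cc(X,\mathcal X,\mu)$ also has an \emph{outer Pinsker algebra} $\Pi_\Sigma(X)$, which contains the ordinary one. It is defined by counting only those microstates of a factor which lift to $X$. If $\Pi_\Sigma(X)$ is trivial, the action has \emph{completely positive entropy in the presence}. Hayes \cite[Theorem 1.1]{Hay} proved that
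\begin{equation}\label{E:product}
\Pi_\Sigma(X\times Y)=\Pi_\Sigma(X)\otimes\Pi_\Sigma(Y)
\end{equation}
if both actions are \emph{strongly sofic}, that is, if both admit measures on microstates which converge locally and doubly empirically in the sense of Austin \cite{Aus}. Seward \cite{Sew} proved a parallel theorem for Rokhlin entropy. Alpeev \cite{Alp} constructed, for every sofic group, special approximations for which all sofic actions are strongly sofic, so that \eqref{E:product} applies to them.

Hayes observed that the known failures of \eqref{E:product} come from products with no microstates. He asked for a counterexample, for either kind of Pinsker factor, in which the product does have microstates. Our main theorem gives one for both kinds at once.

\begin{thm}\label{T:main}
There are a finitely generated, residually finite group $G$, a free, mixing action $G\cc(X,\mu)$ with a finite generating partition, and a sofic approximation $\Sigma$ consisting of homomorphisms, so that the following hold with respect to $\Sigma$ and to each of its subsequences:
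\begin{enumerate}[(i)]
\item $G\cc(X,\mu)$ has completely positive entropy in the presence;
\item $G\cc(X\times X,\mu\otimes\mu)$ has microstates, and its entropy is $0$.
\end{enumerate}
\end{thm}

Thus both Pinsker factors of $X$ are trivial, while both Pinsker factors of $X\times X$ are the whole system. The next theorem shows that the hypothesis in Hayes's theorem cannot be dropped for even one of the two actions.

\begin{thm}\label{T:one}
For the same $G$ and $X$, there are a sofic approximation $\Sigma'$ and an action $G\cc(Y,\nu)$ with the following properties. With respect to $\Sigma'$, the action on $X$ is strongly sofic and has positive entropy, the product $X\times Y$ has microstates, and $\mathcal X\subseteq\Pi_{\Sigma'}(X\times Y)$. In particular, \eqref{E:product} fails.
\end{thm}

Bowen asked whether two positive sofic entropies of a process must be equal, and whether the sofic entropy of a free ergodic action equals its Rokhlin entropy whenever it is not $-\infty$ \cite[Problems 1 and 2]{BowEx}. Dependence on the approximation was established for topological entropy by Airey--Bowen--Lynch \cite{ABL}, and for mean dimension by Li--Liu \cite{LL}. In those results the local statistics of the microstates are not fixed. To our knowledge the measure-theoretic questions have remained open. Both have negative answers.

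\begin{thm}\label{T:depend}
For the same $G$ and $X$, there is a sofic approximation $\Sigma''$ for which $X$ is strongly sofic and $h_{\Sigma''}(X)=0$. Consequently $0=h_{\Sigma''}(X)<h^{\mathrm{Rok}}(X)$, and the product of $X$ with the Bernoulli $2$-shift has two different positive, finite sofic entropies.
\end{thm}

Hayes also left open whether there are general conditions giving a product formula for the ordinary Pinsker factor. A short deduction from his theorem shows that his own hypothesis suffices.

\begin{prop}\label{P:inner}
Let two actions of a sofic group be strongly sofic with respect to the same sofic approximation. Then the ordinary Pinsker factor of their product is the product of their ordinary Pinsker factors.
\end{prop}

Our group is the free product of a free group with a subgroup of $SL_3(\F_q[t])^2$. We do not know whether such examples exist for free groups or among algebraic actions, and we prove nothing about the product formula for Rokhlin entropy.

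Let us describe the proof. We construct local linear equations $D\pi=\kappa x$, where $x$ ranges over a code and $\kappa$ is a variable multiplier. There are two kinds of multipliers whose solutions have identical local statistics, although one kind has exponentially more solutions than the other. The difference is hidden by an operator which, like the Ornstein--Weiss map \cite{OW}, is onto over the infinite group and far from onto over its finite quotients. This device is modelled on Naor's commitment scheme and its equivocal form \cite{Naor,DIO}.

The action $X$ consists of three such systems, arranged so that at least one always has few solutions. Random parity checks, as in Gallager's codes \cite{Gal}, then remove all of these few solutions except for some which we plant. One planted solution leaves the other two systems free, and this gives completely positive entropy. We correlate it with all the other planted solutions, so that it cannot be used in $X\times X$. Planted sofic approximations appear in \cite{ABL}, and parity checks were used to obtain completely positive entropy by Austin--Bowen--Shriver \cite{ABS}.

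The code is a Tanner code on a coset complex of Kaufman--Oppenheim \cite{KO}, of the type introduced by Dinur--Liu--Zhang \cite{DLZ}. Gulshen--Kaufman \cite{GK} put self-dual Reed--Muller codes on these complexes and obtained quantum codes of positive rate. We change the local code so that the Euler characteristic changes sign, which gives the classical code positive rate. The handling of binary digits is in the spirit of lifted codes \cite{GKS}. Other Tanner codes with a multiplication property have recently appeared in \cite{GTZ,Mult}; we do not use them.

The paper is organized as follows. Section \ref{S:prelim} collects facts about microstates, and Section \ref{S:equations} constructs the code and the equations. Section \ref{S:action} constructs the action and its sofic approximations. We prove Theorem \ref{T:main} in Section \ref{S:failure}, and the remaining results in Section \ref{S:strong}.

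\section{Preliminaries on Microstates}\label{S:prelim}

\subsection{Two criteria for the outer Pinsker algebra}

Throughout the paper, groups act on finite sets $V=V_i$ on the right, and $n=|V_i|\to\infty$. We often suppress the index $i$. The homomorphisms $\sigma_i(g)v=vg^{-1}$ form a sofic approximation $\Sigma$ if every $g\ne1$ has $o(n)$ fixed points.

Let $A$ be a finite set, and let $G$ act on $A^G$ by left shifts. For $w\in A^V$ and $v\in V$, define $w^v\in A^G$ by $w^v(g)=w(vg)$, and let $P_w=\frac1n\sum_v\delta_{w^v}$ be the empirical distribution. For an invariant measure $\mu$,
\[h_\Sigma(\mu)=\inf_{O}\limsup_{i\to\infty}\frac1n\log|\{w\in A^V:P_w\in O\}|,\]
where $O$ ranges over weak$^*$ neighborhoods of $\mu$. A \emph{microstate sequence} for $\mu$ is a sequence $w_i$, defined for infinitely many $i$, with $P_{w_i}\to\mu$.

Let $\alpha$ be a finite observable. Given a finite observable $\gamma$ refining $\alpha$, a finite $F\subseteq G$ and $\delta>0$, consider the labelings of $V$ whose $F$-statistics are $\delta$-close to those of $\gamma$, and count the $\alpha$-labelings which they induce. The entropy of $\alpha$ in the presence of $X$ is the infimum over $\gamma,F,\delta$ of the upper exponential growth rate of this number. The sets whose indicators have entropy at most $0$ in the presence form the invariant sigma-algebra $\Pi_\Sigma(X)$ \cite[Corollary 2.11]{Hay}.

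\begin{lem}\label{L:upper}
Let $\lambda$ be an invariant measure on $(A\times A')^G$, and let $\mathcal L_i\subseteq A^{V_i}$ have size $e^{o(n)}$. Suppose every microstate sequence $(w_i,w_i')$ for $\lambda$ has a subsequence along which $w_i$ is at Hamming distance $o(n)$ from $\mathcal L_i$. Then the projection to $A^G$ is measurable for the outer Pinsker algebra of $\lambda$. If $A'$ is a point, then $h_\Sigma(\lambda)\le0$.
\end{lem}

\begin{proof}
Fix $\delta>0$. For large $i$, the first coordinate of every sufficiently good microstate is within $\delta n$ of $\mathcal L_i$, since otherwise we could select a sequence contradicting the hypothesis. The exponential growth rate of this neighborhood of $\mathcal L_i$ tends to $0$ with $\delta$.
\end{proof}

\begin{defn}
A sequence of random configurations $w_i\in A^{V_i}$ \emph{concentrates on} $\nu$ if for every neighborhood $O$ of $\nu$ there is a $c>0$ with $\PP(P_{w_i}\notin O)\le e^{-cn}$ for all large $i$.
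\end{defn}

Concentration is preserved by block maps, by changing $o(n)$ entries, and by conditioning on events of probability $e^{-o(n)}$. By McDiarmid's inequality, adjoining an independent i.i.d.\ labeling gives concentration on the product with the Bernoulli measure. The next criterion plays the role of model-mixing in \cite{AB,ABS}. We write $\mu\otimes_\cF\mu$ for the relatively independent self-joining over an invariant sigma-algebra $\cF$.

\begin{lem}\label{L:lower}
Let $w_i,w_i'$ be independent and identically distributed. If $(w_i,w_i')$ concentrates on $\mu\otimes_\cF\mu$, then the outer Pinsker algebra of $\mu$, along any subsequence, is contained in $\cF$.
\end{lem}

\begin{proof}
Let $\alpha$ be the indicator of a set not in $\cF$. Under $\mu\otimes_\cF\mu$, the two copies of $\alpha$ differ with some probability $7\eps>0$. Choose a cylinder observable $\alpha_0$ with $\mu(\alpha\ne\alpha_0)<\eps$. There is a $c>0$ so that, with probability at least $1-e^{-cn}$, the labelings $v\mapsto\alpha_0(w^v)$ and $v\mapsto\alpha_0((w')^v)$ differ at more than $5\eps n$ points.

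Now fix $\gamma,F,\delta$. Approximate $\gamma$ closely by a cylinder observable $\gamma'$, and let $\alpha'$ be the induced approximation of $\alpha$. With probability at least $1/2$, the $\gamma'$-labeling of $w$ has $F$-statistics $\delta$-close to those of $\gamma$, and its $\alpha'$-labeling is within $2\eps n$ of its $\alpha_0$-labeling. Condition both $w$ and $w'$ on this event. Their $\alpha'$-labelings then coincide with probability at most $4e^{-cn}$, so at least $e^{cn}/4$ different $\alpha'$-labelings occur. As $c$ does not depend on $\gamma,F,\delta$, the entropy of $\alpha$ in the presence is at least $c$.
\end{proof}

\subsection{Gluing along free generators}

Throughout this subsection, $V_i=H/H_i$, where the $H_i$ are finite-index normal subgroups of an infinite group $H$ which decrease to $\{1\}$. Let $S$ be a finite set and $G=H*F(S)$. The cosets $gH$ form a tree, with an edge from $gH$ to $gsH$ for each $g\in G$ and $s\in S$.

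Let $\nu$ be an invariant measure on $A^H$. For $s\in S$, let $\beta_s,\beta_s'\colon A\to A'$ be maps which are uniformly distributed under the one-site marginal of $\nu$. The \emph{glued measure} $\widetilde\nu$ on $A^G$ is defined as follows. Sample the configuration on $H$ from $\nu$. Then move outward in the tree, sampling each new coset from $\nu$ conditioned on the relation
\begin{equation}\label{E:glue}
\beta_s'(w(gs))=\beta_s(w(g))
\end{equation}
for the edge just crossed. Consider patterns on the cosets of a finite subtree which specify the endpoints of its edges and satisfy \eqref{E:glue}. Their joint probability is the product of their $\nu$-probabilities, multiplied by $|A'|$ for each edge. This does not depend on the root, so $\widetilde\nu$ is $G$-invariant.

\begin{lem}\label{L:glue}
For every neighborhood $\widetilde O$ of $\widetilde\nu$, there are a neighborhood $O$ of $\nu$ and a $c>0$ so that the following holds for large $i$. Let $w\in A^V$ have its $H$-empirical distribution in $O$. Let the elements of $S$ act by independent permutations, uniformly chosen subject to $\beta_s'(w(vs))=\beta_s(w(v))$ for all $v$, assuming that such permutations exist. Then the $G$-empirical distribution of $w$ lies in $\widetilde O$ with probability at least $1-e^{-cn}$. Moreover, each fixed $g\ne1$ has $O(1)$ fixed points in expectation.
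\end{lem}

\begin{proof}
Fix finite windows in the cosets of a finite subtree containing $H$, which include the endpoints of its edges. Start at a uniform point of $V$, and expose the permutations along these edges one at a time. Each step lands at a uniform point of a level set of $\beta_s\circ w$ or $\beta_s'\circ w$, apart from $O(1)$ points already used. If $O$ is small, these level sets have at least $n/(2|A'|)$ points. So the windows visited are disjoint with probability $1-O(1/n)$, and up to an error $O(1/n)$ the pattern in each new window has the conditional distribution given by $P_w$.

This proves the assertion about fixed points. It also shows that the expected frequency of a cylinder set is close to its $\widetilde\nu$-measure when $O$ is small. Composing one permutation with a transposition changes this frequency by $O(1/n)$, so Azuma's inequality completes the proof.
\end{proof}

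\section{Equations Whose Rank Is Locally Invisible}\label{S:equations}

\subsection{A self-orthogonal Tanner code}

Let $m$ be a large odd integer, $q=2^{3m}$, and $\F=\F_q$. For $j\in\mathbb Z/3$ and $\tau\in\F$, set
\[a_j(\tau)=1+\tau tE_{j,j+1}\in SL_3(\F[t]),\qquad A_j=\{a_j(\tau):\tau\in\F\}.\]
Let $\Gamma=\langle A_1,A_2,A_3\rangle$. For $i\ge3$, its image $Q_i$ modulo $t^i$ is a finite $2$-group.

Divide $\{0,\dots,3m-1\}$ into three intervals of length $m$, called \emph{blocks}. Call a subset $I$ \emph{small} if it meets at least two blocks in fewer than $m/2$ points each. Let $R\subseteq\F^\F$ be spanned by the monomials $\tau^I=\prod_{l\in I}\tau^{2^l}$ with $I$ small.

Subsets of small sets are small, so $R$ contains the constants and is invariant under translations. Exactly one of $I,I^c$ is small, so $\dim R=q/2$. The sum $\sum_\tau\tau^e$ is nonzero only if $e$ is a positive multiple of $q-1$. Thus $\sum_\tau\tau^I\tau^{I'}\neq0$, for small $I$ and $I'$, would force $I'=I^c$. Hence $R=R^\perp$.

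Let $R_j$ be the space of $x\in\F^{Q_i}$ for which $\tau\mapsto x(ga_j(\tau))$ belongs to $R$ for every $g$. It is a direct sum of copies of $R$, so it is self-dual. Our code is
\[C_i=R_1\cap R_2\cap R_3,\qquad C_i^\perp=R_1+R_2+R_3.\]

\begin{prop}\label{P:rate}
If $m$ is large enough, then $\dim C_i\ge|Q_i|/50$ for all $i\ge3$.
\end{prop}

\begin{proof}
Since $(R_1+R_2)\cap R_3\supseteq (R_1\cap R_3)+(R_2\cap R_3)$, we have
\[|Q_i|-\dim C_i=\dim(R_1+R_2+R_3)\le\tfrac32|Q_i|-\sum_j\dim(R_j\cap R_{j+1})+\dim C_i.\]
By cyclic symmetry, it is enough to show that $\dim(R_1\cap R_2)\ge0.18|Q_i|$. This space is a direct sum over the cosets of $\langle A_1,A_2\rangle$, so we may work on that group.

Its elements are $1+atE_{12}+btE_{23}+zt^2E_{13}$ with $(a,b,z)\in\F^3$. Put $z'=z+ab$. Right multiplication by $a_1(\tau)$ fixes $b,z$ and sends $(a,z')$ to $(a+\tau,z'+\tau b)$. Right multiplication by $a_2(\tau)$ fixes $a,z'$ and sends $(b,z)$ to $(b+\tau,z+\tau a)$. Consider the eight polynomials
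\[1;\qquad a,\ z',\ az';\qquad b,\ z,\ bz;\qquad zz'.\]
Each has degree at most $2$ in $\tau$ along every coset of $A_1$ or $A_2$. The first and third groups are constant along $A_1$, and the first and second groups are constant along $A_2$.

\emph{Claim 1: the $q^3$ products $\prod_{l<3m}\phi_l^{2^l}$, with each $\phi_l$ in this list, form a basis for the functions on $\F^3$.}

Give $a,b,z$ the degrees $1,1,2$. The eight polynomials are homogeneous and form a basis modulo $(a^2,b^2,z^2)$. So they generate $\F[a,b,z]$ as a module over $\F[a^2,b^2,z^2]$. By iteration, the products generate it over $\F[a^q,b^q,z^q]$. Write a homogeneous polynomial in this way, with homogeneous coefficients, and replace $a^q,b^q,z^q$ by $a,b,z$ in the coefficients. The function is unchanged, and every term with a nonconstant coefficient drops in degree. By induction on the degree the products span all functions, which proves the claim.

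For a given product, let $I$ be the set of $l$ for which $\phi_l$ is not constant along $A_1$. Define $I'$ in the same way using $A_2$.

\emph{Claim 2: if $I$ meets two blocks in fewer than $m/2-1$ points each, then the product lies in $R_1$. The same holds for $I'$ and $R_2$.}

Along a coset of $A_1$, the product is a combination of powers of $\tau$ with exponents $\sum_{l\in I}\epsilon_l2^l$, where $\epsilon_l\in\{0,1,2\}$. Suppose a block contains $k$ points of $I$. Its contribution, divided by the place value of its lowest digit, is at most $2^{m+1}-2$ and has binary digit sum at most $k$. When we add the three contributions and reduce by $\tau^q=\tau$, each block receives a carry of at most $1$; the top block carries into the bottom one. So the reduced exponent has at most $k+1$ ones in this block. This proves the claim.

Now choose a product uniformly. The pairs $(1_I(l),1_{I'}(l))$ are independent pairs of fair bits with correlation $-1/2$. Let $m\to\infty$, and call a set \emph{low} in a block if it has fewer than $m/2-1$ points there. By the central limit theorem, $I$ and $I'$ are both low in a given block with probability tending to $\frac14+\frac1{2\pi}\arcsin(-\frac12)=\frac16$. Each is low without the other with probability tending to $\frac13$. So the probability that each is low in at least two blocks tends to
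\[\Big(\frac16\Big)^3+3\Big(\frac16\Big)^2\frac56+6\cdot\frac16\cdot\frac13\cdot\frac13=\frac5{27}>0.18.\qedhere\]
\end{proof}

We fix such an $m$ for the rest of the paper.

\subsection{Multipliers}

Let $p=3q/2$. For an $\F^p$-valued function $\pi$ on $\Gamma$ or on $Q_i$, define
\[(\partial\pi)(g)=\sum_j\sum_{I\text{ small}}\sum_{\tau\in\F}\tau^I\pi_{j,I}(ga_j(\tau)).\]
Let $d$ be the restriction of $\partial$ to the three components with $I=\varnothing$. Its image consists of the sums $f_1+f_2+f_3$, where $f_j$ is constant on the cosets $gA_j$.

\begin{lem}\label{L:mult}
\begin{enumerate}[(i)]
\item On $\Gamma$, the maps $d$ and $\partial$ are onto $\F^\Gamma$.
\item On $Q_i$, we have $\im\partial=C_i^\perp$. If $x\in C_i$, then every pointwise product $(d\theta)x$ lies in $\im\partial$.
\item There are an $i_0$ and a function $\omega$ on $Q_{i_0}$ so that, for all $i\ge i_0$, the map $C_i\to\coker\partial$ given by $x\mapsto\omega x$ has rank at least $|Q_i|/100$. Here $\omega$ is pulled back to $Q_i$.
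\end{enumerate}
\end{lem}

\begin{proof}
(i): The image of $d$ is closed. If it is proper, some nonzero, finitely supported function has sum zero on every coset $gA_j$. Choose $g$ in its support to maximize the sum of the degrees of the three columns, and choose $j$ so that column $j$ of $g$ has the largest degree. For $\tau\neq0$, right multiplication by $a_j(\tau)$ raises the degree of column $j+1$ and fixes the other columns. So $gA_j$ meets the support only in $g$, a contradiction.

(ii): The $j$th part of $\partial$ has image $R_j$. If $f_j$ is constant on the cosets of $A_j$, then $f_jx\in R_j$.

(iii): We use the monotonicity of dimensions in $2$-group covers, as in \cite{BLLS}. Let $c_i=\dim C_i/|Q_i|$ and $c=\inf c_i\ge1/50$. Choose $i_0$ with $c_{i_0}\le3c/2$. Let $\omega$ be the indicator of a set of coordinates onto which $C_{i_0}$ projects bijectively. Write the rank in question as $r_i|Q_i|$. The form $\sum_g\omega(g)x(g)x'(g)$ is nondegenerate on $C_{i_0}$, so $r_{i_0}=c_{i_0}$. The space
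\[K_i=\{(x,\pi):x\in C_i,\ \partial\pi=\omega x\}\]
has dimension $(2c_i-r_i+p-1)|Q_i|$. The $2$-group $P=\ker(Q_i\to Q_{i_0})$ acts on it by left translation, with fixed space $K_{i_0}$. In characteristic $2$, a finite-dimensional $\F[P]$-module $K$ embeds in $\dim K^P$ copies of $\F[P]$. Hence $\dim K_i\le|P|\dim K_{i_0}$. This says that $2c_i-r_i\le c_{i_0}$, and so $r_i\ge c/2$.
\end{proof}

From now on $i\ge i_0$, and we work with functions of two variables, on $\Gamma^2$ or $Q_i^2$. A subscript on $d$ or $\partial$ shows the variable in which it acts, and $\omega$ is a function of the first variable. For $\F^p$-valued $\pi',\pi''$ and $\F^p\otimes\F^p$-valued $\gamma$, set
\[D(\pi',\pi'')=\partial_1\pi'+\partial_2\pi'',\qquad E\gamma=(\partial_2\gamma,\partial_1\gamma).\]
Then $DE=0$. Moreover,
\begin{equation}\label{E:exact}
\text{on $\Gamma^2$, the map $D$ is onto and $\ker D=\im E$.}
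\end{equation}
Indeed, by Lemma \ref{L:mult} (i) the transpose of $\partial$ embeds $P_0=\F[\Gamma]$ in $P_1=\F[\Gamma]^p$. Exactness is dual to the identity $(P_1\otimes P_0)\cap(P_0\otimes P_1)=P_0\otimes P_0$.

For a function $\kappa$ on $Q_i^2$, let $\rk\kappa$ be the rank of the map
\[C_i\otimes\F^{Q_i}\longrightarrow\coker D=\coker\partial\otimes\coker\partial,\qquad x\mapsto\kappa x.\]
This rank is subadditive, unchanged by nonzero scalars, and at most the size of the support of $\kappa$. By Lemma \ref{L:mult} and Proposition \ref{P:rate}, it vanishes on $\im d_1$, and $\rk\omega\ge|Q_i|^2/5000$.

We call $\kappa$ \emph{tight} if $\rk\kappa\ge|Q_i|^2/20000$. We say that $\kappa$ has \emph{class} $e\in\F$ if $\kappa\in e\omega+\im d_1$. A sequence has \emph{approximate class} $e$ if this holds after changing $o(|Q_i|^2)$ values. The properties just listed give the following.

\begin{lem}\label{L:tight}
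A sequence has at most one approximate class. If a sum of at most three sequences has a nonzero approximate class, then for every large $i$ one of the summands is tight.\qed
\end{lem}

\subsection{The equations and their local statistics}

Let $N=10^5$. We consider tuples of functions
\[u=(\xi,\ \xi+\eta,\ \xi+\eta',\ x_1,\pi_1,\dots,x_N,\pi_N),\]
where the $\pi_l$ are $\F^{2p}$-valued and the other entries are $\F$-valued. We call $\eta,\eta'$ the \emph{keys} of $u$, and $\kappa=\omega+\eta+\eta'$ its \emph{multiplier}. A tuple on $Q_i^2$ is a \emph{solution} if
\begin{equation}\label{E:system}
x_l\in C_i\otimes\F^{Q_i},\qquad D\pi_l=\kappa x_l\qquad(1\le l\le N).
\end{equation}
We express the first condition by the parity checks of $R$. For fixed keys, \eqref{E:system} is then a system of $O(|Q_i|^2)$ local linear equations.

Let $H=\ker(\Gamma\to Q_{i_0})\times\Gamma$, and let $V_i$ be its image in $Q_i^2$. Note that $n=|V_i|$ is a power of $2$. Choose a transversal $T$ with $\Gamma^2=HT$. We identify a function $f$ on $\Gamma^2$ with the function $h\mapsto(f(hg))_{g\in T}$ on $H$, and similarly for $Q_i^2$ and $V_i$. Then $\omega$ becomes constant, and our operators become block maps. After choosing a basis of $\F$ over $\F_2$, a tuple on $Q_i^2$ becomes an element $u\in(\F_2^M)^V$ for some fixed $M$. We call its components $u_1,\dots,u_M\in\F_2^V$ the \emph{layers}, and we take $u_1$ to be a layer of $\xi$.

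There are $2^{an}$ functions $Q_i^2\to\F$, where $a=3m|Q_{i_0}|\ge3$. The number of solutions with given keys is $2^{\Delta_in}q^{-N\rk\kappa}$, where $a\le\Delta_i\le M$ and $\Delta_i$ does not depend on the keys. Pass to a subsequence on which $\lfloor\Delta_i\rfloor$ is a constant $r+2$, so that $r\ge1$. Summing over the keys, there are at most $2^{(\Delta_i+2a-5a)n}\le2^{(r-6)n}$ solutions with a tight multiplier.

Let $\mathcal U_i$ be the set of tuples which have a tight multiplier and violate at most $\eps_0n$ of the equations. Take $\eps_0>0$ so small that there are at most $2^n$ possible error vectors. An inhomogeneous system has no more solutions than the homogeneous one, so
\begin{equation}\label{E:few}
|\mathcal U_i|\le2^{(r-1)n}.
\end{equation}

We next remove the part of the code which carries no entropy. For $\lambda\in\F[\Gamma]$, write $(\lambda\star x)(g)=\sum_h\lambda(h)x(gh)$. Pass to a subsequence on which $\dim(\lambda\star C_i)/|Q_i|$ converges for every $\lambda$. Let $J$ be the set of $\lambda$ for which the limit is $0$. It is a left-invariant subspace which contains the local parity checks and does not contain $\delta_1$. Put $\mathcal C=J^\perp\subseteq\F^\Gamma$.

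Enumerate $J$, and let $C_i^\circ\subseteq C_i$ be defined by the equations $\lambda\star x=0$ for a slowly growing initial segment of $J$. Then $C_i^\circ$ is invariant under left translations and has codimension $o(|Q_i|)$ in $C_i$.

\begin{defn}\label{D:standard}
For keys $\eta,\eta'$ on $\Gamma^2$, define the law $\nu_{\eta,\eta'}$ of a tuple as follows. Choose $\xi$ from Haar measure, and each $x_l$ from Haar measure on $\mathcal C^\Gamma=\{x:x(\cdot,g)\in\mathcal C\text{ for all }g\}$. Then choose each $\pi_l$ from Haar measure on the coset $D^{-1}(\kappa x_l)$. All choices are made independently.

For keys on $Q_i^2$ whose multiplier has class $e$, define the \emph{standard random solution} in the same way. Here $\xi$ is uniform, each $x_l$ is uniform in
\[C_i^\circ\otimes\F^{Q_i}\quad\text{if }e=0,\qquad\qquad C_i^\circ\otimes\im\partial\quad\text{if }e\ne0,\]
and each $\pi_l$ is uniform in $D^{-1}(\kappa x_l)$.
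\end{defn}

The last set is nonempty, because $(d_1\theta)x_l\in\im\partial_1$, and $\omega x_l\in\im\partial_2$ when $e\ne0$. We record two further facts.
\begin{enumerate}
\item[(S1)] Under $\nu_{\eta,\eta'}$, every single bit of $u$ is fair. For $x_l$ this holds because $\delta_1\notin J$, and for $\pi_l$ because every coordinate of $E$ is a nonzero $\F$-linear functional.
\item[(S2)] If $e=0$ and $i$ is large, the standard random solution is uniform on an affine space with at least $2^{(r+7/4)n}$ points. Its first layer is uniform on $\F_2^V$.
\end{enumerate}
The next lemma shows that local statistics cannot detect the class.

\begin{lem}\label{L:local}
Let $z$ be a sequence of random configurations which concentrates on an $H$-invariant measure $\nu$, and fix $e\in\F$.
\begin{enumerate}[(i)]
\item Let $\eta=e\omega+d_1\theta$, with $\theta$ uniform and independent of $z$. Then $(z,\eta)$ concentrates on the product of $\nu$ with Haar measure.
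\item Suppose $z$ includes keys $\eta,\eta'$ whose multiplier has class $e$. Given $z$, let $u$ be the standard random solution with these keys. Then $(z,u)$ concentrates on $\int\delta_z\otimes\nu_{\eta,\eta'}\,d\nu(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from Lemma \ref{L:mult} (i). For (ii) we adjoin the entries of $u$ one at a time, absorbing each into $z$. There is nothing to prove for $\xi$.

Let $x$ be uniform in $C_i^\circ\otimes\F^{Q_i}$. It suffices to consider test functions $f(z)\chi(x)$, where $|f|\le1$ is a real cylinder function and $\chi(x)=(-1)^{\operatorname{Tr}\langle\lambda,x\rangle}$ with $\lambda\in\F[\Gamma^2]$. If all the rows $\lambda(\cdot,g)$ lie in $J$, then $\chi=1$ on $\mathcal C^\Gamma$, and also $\chi(x^v)=1$ for large $i$.

Otherwise $x\mapsto\lambda\star x$ has rank at least $cn$, for some $c>0$. To see this, select a positive proportion of the rows of $\lambda\star x$ which depend on disjoint sets of rows of $x$; each has rank at least a constant times $|Q_i|$. So there is a set $I\subseteq Q_i^2$, with $|I|\ge cn$, on which the values of $\lambda\star x$ are independent and uniform. The same holds for every left translate of $I$. The average of $1_V(v)f(z^v)\chi(x^v)$ over $v\in Q_i^2$ is the mean of its averages over these translates. By Jensen's inequality, as in \cite{Jan}, its moment generating function at $t$ is at most $e^{t^2/(2|I|)}$. Hence it is exponentially concentrated at $0$, as required.

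A uniform element of $C_i^\circ\otimes\im\partial$ is obtained by applying $\partial_2$ to $p$ independent copies of $x$. The map $\partial_2\colon(\mathcal C^\Gamma)^p\to\mathcal C^\Gamma$ is onto, since its transpose $(P_0/J)\otimes P_0\to(P_0/J)\otimes P_1$ is injective. So the limit is the same when $e\neq0$.

Finally, the law of $\pi_l$ is unchanged if we add $E\gamma$ with $\gamma$ uniform and independent. Condition on everything but $\gamma$. By \eqref{E:exact}, for large $i$ the expectation of a cylinder function at $v$ is its Haar average over the coset $D^{-1}((\kappa x_l)^v)$ on $\Gamma^2$. This average is a continuous function of $z^v$. McDiarmid's inequality in $\gamma$ and the concentration of $z$ complete the proof.
\end{proof}

\section{The Action and Its Sofic Approximations}\label{S:action}

\subsection{The construction}

Let $L\ge8$ be an even integer. It must be large enough for Proposition \ref{P:rigid} and Lemma \ref{L:moment}, whose requirements depend only on $M$ and $r$. Set
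\[S=\{1,\dots,r\}\times\{1,\dots,M\}\times\{1,\dots,L\},\qquad G=H*F(S).\]
The group $G$ is finitely generated and residually finite, since both free factors are. The first coordinate divides $S$ into $r$ \emph{rounds}, and we write $j(s)$ for the second coordinate of $s$. Let $Z\subseteq\F_2^S$ consist of the vectors with sum zero in each round.

Let $\cG$ be a finite directed graph with $k$ edges. We assume that it has no loops or isolated vertices, and at most one edge between any two vertices. Define an $H$-invariant measure $\nu_\cG$ by giving each vertex $a$ an independent Haar-distributed key $\eta_a$, and then giving each edge $f=ab$ an independent tuple $u^f$ with law $\nu_{\eta_a,\eta_b}$. Adjoin to each edge an independent, i.i.d.\ uniform, $Z$-valued process $y^f$, and glue using
\[\beta_s=(y^f_s)_f,\qquad\beta'_s=(u^f_{j(s)})_f.\]
Both maps are uniform on $\F_2^k$, by (S1). In the glued measure $y^f_s(g)=u^f_{j(s)}(gs)$, so we may regard that measure as a law $\mu_\cG$ for $(u^f)_f$ alone.

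By (S1), the maps $\beta_s,\beta_s'$ are uniform even when all the keys are given. Conditioning on one of them therefore leaves the law of the keys unchanged, and affects each edge separately. Applying this at every step of the gluing gives the following description.

\begin{lem}\label{L:structure}
Under $\mu_\cG$, the keys $\eta_a$ are independent Bernoulli processes on $G$. Given the keys, the processes $u^f$ are independent. The conditional law of $u^{ab}$ is a function of $(\eta_a,\eta_b)$ which does not depend on $\cG$.\qed
\end{lem}

\begin{defn}
We let $(X,\mu)$ be the shift action with measure $\mu_\cG$, where $\cG$ is a directed $3$-cycle. We write its points as $w=(u^1,u^2,u^3)$, and let $\cF_j$ be the sigma-algebra generated by the process $u^j$.
\end{defn}

The action is free, since it factors onto a Bernoulli shift.

We now define random actions of $G$ on $V$. Label each vertex $a$ of $\cG$ by some $e_a\in\F$. Take independent keys $\eta_a=e_a\omega+d_1\theta_a$, and standard random solutions $u^f$ on the edges. By Lemma \ref{L:local}, we may fix outcomes whose empirical distributions converge to $\nu_\cG$. Change $o(n)$ bits of the $u^f$ so that, for each $j$, the map $(u^f_j)_f\colon V\to\F_2^k$ is exactly equidistributed. We call the resulting $u^f$ the \emph{planted} tuples, and we keep the notation $\eta_a$ for the unaltered keys.

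Choose $y^*=(y^f)_f\colon V\to Z^k$ uniformly among exactly equidistributed functions. Then let the elements of $S$ act by independent permutations, uniform subject to
\[u^f_{j(s)}(vs)=y^f_s(v)\qquad\text{for all $f$ and $v$.}\]
Define the linear map $B\colon(\F_2^M)^V\to(\F_2^r)^V$ by letting $(Bu)(v)$ list the sums $\sum_su_{j(s)}(vs)$ over the $r$ rounds. We write $|Bu|$ for the number of nonzero bits. Since $L$ is even, $B$ vanishes on the $\F_2$-span $\mathcal P$ of the planted tuples and the constant functions. Let $\dist(u)$ be the Hamming distance in bits from $u$ to $\mathcal P$, divided by $n$.

\subsection{Rigidity of tuples with a tight multiplier}

For a set $I$ of edges, put
\[\widehat u_j(I)=\frac1n\sum_v(-1)^{u_j(v)+\sum_{f\in I}u_j^f(v)},\qquad\Phi(u)=\sum_I\prod_{j=1}^M\widehat u_j(I)^L.\]
Then $\Phi(0)=1$. For every $I$ we have $\sum_j(1-|\widehat u_j(I)|)\ge2\dist(u)$, and so $\prod_j|\widehat u_j(I)|\le e^{-2\dist(u)}$. Bessel's inequality gives $\sum_I\widehat u_1(I)^2\le1$. As $2(L-4)\ge L$, it follows that
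\begin{equation}\label{E:Phi}
0\le\Phi(u)\le e^{-L\dist(u)}\max_I\widehat u_1(I)^2\le1.
\end{equation}
For a list $\mathbf u$ of $t\le4$ tuples, let $\Psi(\mathbf u)=\sum_{\epsilon\in\F_2^t}\Phi(\epsilon\cdot\mathbf u)$, where $\epsilon\cdot\mathbf u$ is the corresponding linear combination. In this section, implied constants may depend on $\cG$.

\begin{lem}\label{L:prob}
For all fixed $\mathbf u$ and $\mathbf b$,
\[\PP(B\mathbf u=\mathbf b)\le n^{O(1)}\big(2^{-t}\Psi(\mathbf u)\big)^{rn}.\]
If $u$ is a single tuple and $W=L\dist(u)\in(0,1]$, then also $\PP(Bu=b)\le n^{O(1)}(W^{W/2}e^W)^{rn}$.
\end{lem}

\begin{proof}
Consider an independent model, in which the $y^*(v)$ are i.i.d.\ uniform and each point $vs$ is chosen independently and uniformly in the required level set. Condition on two events: $y^*$ is equidistributed, and for each $s$ the joint values of layer $j(s)$ of the planted tuples and of $\mathbf u$ occur among the points $vs$ exactly as often as in $V$. This asks a bounded number of multinomial vectors to equal their means, so it has probability at least $n^{-O(1)}$. After conditioning, the array of values read has the same law as in the true model.

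In the independent model the $rn$ pairs consisting of a point and a round are independent. Each reads $ML$ independent uniform points, conditioned on the event of probability $2^{-k}$ that the planted sums vanish. By Fourier inversion on $\F_2^{k+t}$, its $t$ sums take any given value with probability at most $2^{-t}\Psi(\mathbf u)$. This proves the first bound.

For the second, add an element of $\mathcal P$ so that $u$ has $Wn/L$ nonzero bits. Let $K$ be the number of ones read by one pair. On the conditioning event, these numbers total $rWn$. Any $ML-1$ of the points read by a pair are independent and uniform. So $\PP(K=l)\le W^l/l!$ for $l<ML$, and $\PP(K=ML)\le W^{ML-1}/(ML-1)!$. With $\zeta=W^{-1/2}$, this gives $\E[\zeta^K;K\ge2]\le W$. A prescribed parity allows only one of $K=0$ and $K=1$, and either contributes at most $1$ to $\E\zeta^K$. Hence $\PP(Bu=b)\le n^{O(1)}(\zeta^{-W}(1+W))^{rn}$.
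\end{proof}

\begin{prop}\label{P:rigid}
Let $L$ be large in terms of $M$ and $r$. For every $\delta>0$ there is an $\eps(\delta)>0$, independent of $\cG$, so that with probability tending to $1$ every $u\in\mathcal U_i$ with $|Bu|\le\eps(\delta)n$ has $\dist(u)\le\delta$.
\end{prop}

\begin{proof}
Fix $b$, and write $W=L\dist(u)$. By Lemma \ref{L:prob} and \eqref{E:Phi}, we have $\PP(Bu=b)\le n^{O(1)}e^{-rn\phi(W)}$, where
\[\phi(W)=\max\Big(\log\frac2{1+e^{-W}},\ \frac W2\log\frac1W-W\Big).\]
Choose $W_0\ge1$ so that $r\phi(W)\ge(r-\frac12)\log2$ for $W\ge W_0$. By \eqref{E:few}, the tuples of $\mathcal U_i$ with $W\ge W_0$ contribute at most $n^{O(1)}2^{-n/2}$ in total.

There is a $c>0$, depending only on $W_0$, with $\phi(W)\ge cW\log(eW_0/W)$ on $(0,W_0]$. The number of tuples with a given value of $W$ in this interval is at most
\[|\mathcal P|\binom{Mn}{Wn/L}\le|\mathcal P|\exp\Big(n\,\frac{1+\log(ML)}L\,W\log\frac{eW_0}W\Big).\]
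Take $L$ with $(1+\log(ML))/L\le c/2$. The tuples with $L\delta\le W\le W_0$ then contribute at most $n^{O(1)}e^{-cL\delta n/2}$. Neither exponential rate depends on $\cG$. If $\eps$ is small, both bounds remain exponentially small after summing over all $b$ with $|b|\le\eps n$.
\end{proof}

\subsection{Microstates over a special edge}

\begin{lem}\label{L:moment}
Let $L$ be large in terms of $M$ and $r$. Let $\mathbf u$ consist of $t\le4$ independent random tuples, each having a uniform first layer and no atom of mass above $2^{-(r+7/4)n}$. Then $\E\,\Psi(\mathbf u)^{(r+1)n}=O(1)$, uniformly over such laws.
\end{lem}

\begin{proof}
Choose $\delta_0>0$ so that Hamming balls of radius $\delta_0n$ in $\F_2^{Mn}$ have at most $2^{n/4}$ points. Take $L$ with $16(r+1)e^{-L\delta_0}\le1/4$. Let $l$ be the dimension of the span of $\{\epsilon:\dist(\epsilon\cdot\mathbf u)\le\delta_0\}$.

Suppose $l_0\geq 1$ linearly independent combinations of the tuples are prescribed. After conditioning on a suitable $t-l_0$ of the tuples, this determines the other $l_0$. So $\PP(l=l_0)=O(2^{-l_0(r+3/2)n})$. On this event, \eqref{E:Phi} gives $\Psi\le2^{l_0}(1+16e^{-L\delta_0})$. Its contribution to the expectation is therefore $O(2^{-n/2}e^{n/4})=O(1)$.

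If $l=0$, then \eqref{E:Phi} gives
\[\Psi^{(r+1)n}\le\sum_{\epsilon\ne0}\sum_I\exp\Big(\frac n4\,\widehat{(\epsilon\cdot\mathbf u)}_1(I)^2\Big).\]
Each coefficient here is an average of $n$ independent fair signs, so each term has expectation at most $\sqrt2$.
\end{proof}

Call an edge $ab$ \emph{special} if $e_a=e_b=0$. Complete such an edge to a directed triangle by adding a new vertex with label $1$. Choose its key at random as before, and choose standard random solutions $u^2,u^3$ on the two new edges. Their multipliers have class $0$, so (S2) applies. Let $\rho_i$ be the law of $w=(u^{ab},u^2,u^3)$; it does not depend on the permutations. Set
\[\mathcal E_i=\{w:|Bu^2|\le\sqrt n,\ |Bu^3|\le\sqrt n\}.\]

\begin{prop}\label{P:many}
\begin{enumerate}[(i)]
\item With probability tending to $1$, we have $\rho_i(\mathcal E_i)\ge2^{-2rn-1}$.
\item For every neighborhood $\widetilde O$ of $\mu\otimes_{\cF_1}\mu$, there is a $c>0$ so that for large $i$
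\[\E\,(\rho_i\otimes\rho_i)\{(w,w')\in\mathcal E_i^2:P_{(w,w')}\notin\widetilde O\}\le e^{-cn}2^{-4rn}.\]
\end{enumerate}
\end{prop}

\begin{proof}
(i): Fix the new key. Then $u^2$ is uniform on a coset of a linear space $U$. Let $b$ be the rank of $B$ on $U$ over $\F_2$. A uniform element of $U$ lies in $\ker B$ with probability $2^{-b}$. So Lemmas \ref{L:prob} and \ref{L:moment} give $\E\,2^{rn-b}\le n^{O(1)}$. Thus $b\ge rn-\sqrt n$ with probability $1-o(1)$, uniformly in the key.

In that case, choose $b$ coordinates of $B$ which are independent on $U$. They all vanish on a proportion $2^{-b}\ge2^{-rn}$ of the coset, and there $|Bu^2|\le\sqrt n$. The same applies to $u^3$, which is independent of $u^2$ given the key. By Markov's inequality, with probability tending to $1$ both rank bounds hold for a set of keys of measure at least $1/2$.

(ii): Let $\cG^+$ be $\cG$ together with two separate completions of the special edge. Let $\mathbf u$ be the list of the four new tuples. By Lemma \ref{L:local}, the planted tuples together with $\mathbf u$ concentrate on $\nu_{\cG^+}$. By Lemma \ref{L:structure}, the two new triangles have joint law $\mu\otimes_{\cF_1}\mu$ under $\mu_{\cG^+}$. Only $e^{o(n)}$ values of $B\mathbf u$ are allowed in $\mathcal E_i^2$, so it suffices to give a uniform bound for one such value $\mathbf b$. Fix a neighborhood $O'$ of $\nu_{\cG^+}$, to be specified, and call $\mathbf u$ \emph{typical} if its joint $H$-empirical distribution with the planted tuples lies in $O'$.

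Lemma \ref{L:moment} applies conditionally on the two new keys. By Lemma \ref{L:prob} and H\"older's inequality, the atypical $\mathbf u$ contribute at most
\[n^{O(1)}2^{-4rn}\,\E[\Psi(\mathbf u)^{rn};\mathbf u\text{ atypical}]\le n^{O(1)}2^{-4rn}\,\PP(\mathbf u\text{ atypical})^{1/(r+1)}.\]
This has the required form for every choice of $O'$.

Now fix a typical $\mathbf u$, and let $\mathbf y_s(v)=\mathbf u_{j(s)}(vs)\in\F_2^4$. Given $y^*$, the functions $\mathbf y_s$ are independent. Each is uniform among the functions with prescribed frequencies on each level set of $y^*_s$. By (S1), these frequencies are close to uniform when $O'$ is small. So, for any $\delta>0$, we can choose $O'$ so that every array $\mathbf y$ has conditional probability at most $e^{\delta n}16^{-|S|n}$. Exactly $16^{(|S|-r)n}$ arrays have round sums $\mathbf b$. Hence
\begin{equation}\label{E:change}
\PP\big(B\mathbf u=\mathbf b,\ P_{(w,w')}\notin\widetilde O\big)\le e^{\delta n}2^{-4rn}\,\vartheta,
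\end{equation}
where $\vartheta$ is the average of $\PP(P_{(w,w')}\notin\widetilde O\mid y^*,\mathbf y)$ over $y^*$ and over an independent uniform array $\mathbf y$ with round sums $\mathbf b$. Arrays which cannot occur contribute zero to this average.

In this average, $(y^*,\mathbf y)$ is obtained from an i.i.d.\ uniform $Z^{k+4}$-valued labeling by conditioning on an event of probability at least $n^{-O(1)}$ and changing $O(\sqrt n)$ entries. Given $(y^*,\mathbf y)$, the permutations are distributed as in Lemma \ref{L:glue} for $\cG^+$. That lemma and McDiarmid's inequality give $\vartheta\le e^{-c'n}$, with a single $c'>0$ valid for all sufficiently small $O'$. Choose $O'$ so that \eqref{E:change} holds with $\delta=c'/2$.
\end{proof}

\begin{cor}\label{C:realize}
For every labeled graph $\cG$, the permutations can be chosen to give a sofic approximation $\Sigma_\cG$ with the following properties.
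\begin{enumerate}[(a)]
\item The empirical distributions of the planted tuples converge to $\mu_\cG$.
\item For every $\delta>0$ and all large $i$, each $u\in\mathcal U_i$ with $|Bu|\le\eps(\delta)n$ has $\dist(u)\le\delta$. Here $\eps(\delta)>0$ does not depend on $\cG$.
\item If $\cG$ has a special edge, there are probability measures $\mu_i$, with atoms of mass at most $2^{-n}$, so that $\mu_i\otimes\mu_i$ concentrates on $\mu\otimes_{\cF_1}\mu$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\mu_i=\rho_i(\,\cdot\mid\mathcal E_i)$. The bound on its atoms follows from (S2) and Proposition \ref{P:many} (i). Soficity and the remaining assertions amount to countably many conditions, indexed by group elements, basic neighborhoods, and $\delta=1,\frac12,\frac13,\dots$. Each holds with probability tending to $1$, by Lemma \ref{L:glue}, Proposition \ref{P:rigid}, or Proposition \ref{P:many} and Markov's inequality. A diagonal choice satisfies each of them for all large $i$.
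\end{proof}

\section{Failure of the Product Formula}\label{S:failure}

\subsection{Classification of microstates}

Choose $e',e''\in\F$ so that $1,e',e''$ are linearly independent over $\F_2$. An \emph{ordinary triangle} is a directed $3$-cycle labeled $0,e',e''$. Each of its edges $ab$ has $e_a+e_b\notin\{0,1\}$. Throughout this subsection, $\cG$ consists of disjoint ordinary triangles and at most one further edge, which is special.

We work either with $\Sigma_\cG$, or with a \emph{diagonal approximation} whose $i$th term is that of $\Sigma_{\cG_i}$. In the second case $\cG_i$ has $K_i$ triangles, and $K_i\to\infty$ slowly. We take the growth so slow that the result is a sofic approximation satisfying (b), that $|\mathcal P|=e^{o(n)}$, and that on every finite window the total variation distance between the statistics of the planted tuples and $\mu_{\cG_i}$ tends to $0$. This is possible because $\eps(\delta)$ does not depend on the graph.

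A sequence of tuples $u$ is a \emph{copy} of the edge $f$ if $u=u^f+c$ outside $o(n)$ points, where $c$ is a constant tuple whose two keys are equal. Both $f$ and $c$ may depend on $i$. The multiplier of a copy agrees with that of $u^f$ outside $o(n)$ points.

\begin{lem}\label{L:copy}
Let $u$ be a microstate sequence for the law of $u^1$ under $\mu$. If its multipliers are tight, then it is a copy of an edge.
\end{lem}

\begin{proof}
For large $i$ we have $u\in\mathcal U_i$, and $|Bu|=o(n)$. By (b), outside $o(n)$ points $u$ equals $\bar u=c+\sum_{f\in I}u^f$ for a set of edges $I$ and a constant $c$. The set $I$ is nonempty, since the bits of $u$ are asymptotically fair.

Consider the same sum under $\nu_\cG$. Let $\bar\kappa$ and $\kappa^f$ be the multipliers of $\bar u$ and $u^f$. The equation $D\bar\pi_1=\bar\kappa\bar x_1$ at a point $g\in T$ says that
\[\sum_{f\in I}(\bar\kappa+\kappa^f)(g)\,x_1^f(g)\]
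equals a certain function of the keys. Given the keys, the values $x^f_1(g)$ are independent and uniform. So the equation fails with conditional probability $1-1/q$ unless all the coefficients vanish.

If $|I|\ge2$, two of the values $\kappa^f(g)$ differ with probability at least $1-1/q$. If $I=\{f\}$, then $\bar\kappa+\kappa^f$ is the sum of the two keys of $c$. Thus, unless $|I|=1$ and those keys are equal, the equation fails at some $g\in T$ with probability at least $(1-1/q)^2>1/2$. Then $u$ would violate at least $n/2$ equations for large $i$, which is impossible.
\end{proof}

\begin{prop}\label{P:classify}
Every microstate sequence $(u^1,u^2,u^3)$ for $\mu$ has a subsequence along which either some $u^j$ is a copy of the special edge, or the $u^j$ are copies of the three edges of an ordinary triangle.
\end{prop}

\begin{proof}
We pass to subsequences freely, and assume that the first alternative never occurs. Consecutive tuples share a key outside $o(n)$ points. So their multipliers satisfy $\kappa^1+\kappa^2+\kappa^3=\omega$ outside $o(n)$ points. By Lemma \ref{L:tight} one of them is tight, say $\kappa^1$. By Lemma \ref{L:copy}, $u^1$ is a copy of an edge $ab$ of an ordinary triangle.

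Now $\kappa^2+\kappa^3$ has approximate class $e_a+e_b\ne0$. So a second tuple is also a copy of an edge of an ordinary triangle. The keys of distinct vertices are asymptotically independent, and so cannot differ by a constant. Since our two tuples share a key, their edges are consecutive in one triangle, and the same constant has been added to their keys.

The keys of the last tuple are therefore those of the third edge, plus this constant. Its multiplier has a nonzero approximate class, because the labels of that edge do not sum to $1$. So it too is a copy of an edge, and its keys show that this is the third edge.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

\begin{proof}
Let $\cG$ consist of two ordinary triangles and a special edge joining their vertices of label $0$. Set $\Sigma=\Sigma_\cG$. Everything below applies to any subsequence of $\Sigma$.

(i): By Corollary \ref{C:realize} (c) and Lemma \ref{L:lower}, we have $\Pi_\Sigma(X)\subseteq\cF_1$. Rotating the triangle gives an automorphism of $(X,\mu)$ which commutes with $G$, and so preserves $\Pi_\Sigma(X)$. Hence
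\[\Pi_\Sigma(X)\subseteq\cF_1\cap\cF_2\cap\cF_3.\]
By Lemma \ref{L:structure}, $\cF_1$ and $\cF_2$ are conditionally independent over their common key. So their intersection is generated by that key, which is independent of $\cF_3$. Thus $\Pi_\Sigma(X)$ is trivial. In particular $X$ has completely positive entropy, and such actions of infinite sofic groups are mixing \cite{HayP}.

(ii): By Corollary \ref{C:realize} (a) and Lemma \ref{L:structure}, the two planted triangles form a microstate sequence for $\mu\otimes\mu$. So $h_\Sigma(X\times X)\ge0$.

Let $(w,w')$ be any microstate sequence for $\mu\otimes\mu$, and apply Proposition \ref{P:classify} to both coordinates. The keys of $w$ are asymptotically independent of those of $w'$. So $w$ and $w'$ cannot contain copies of edges with a common vertex. The special edge has a vertex in common with itself and with each triangle. Hence neither coordinate contains a copy of it, and both are copies of ordinary triangles. Thus, along a subsequence, $(w,w')$ is at distance $o(n)$ from the set $\mathcal P^6$, whose size is bounded. Lemma \ref{L:upper} gives $h_\Sigma(X\times X)\le0$.
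\end{proof}

\section{Applications to Strongly Sofic Actions}\label{S:strong}

We use the following case of \cite[Proposition 3.5]{Hay}. For an approximation by homomorphisms, a shift action with measure $\mu$ is strongly sofic if there are independent, identically distributed configurations $w_i,w_i'$ so that $P_{(w_i,w_i')}\to\mu\otimes\mu$ in probability and $\frac1n\sum_v|\E f(w_i^v)|^2\to0$ for every real continuous $f$ of mean zero. The second condition follows from the first, because the expression equals $\E\int f\otimes f\,dP_{(w_i,w_i')}$.

For a diagonal approximation, choose $w_i$ uniformly among the $K_i$ planted triangles. Two independent choices are distinct with probability $1-1/K_i$. So $X$ is strongly sofic with respect to every diagonal approximation.

\begin{proof}[Proof of Theorem \ref{T:one}]
Let $\Sigma'$ be a diagonal approximation for graphs in which there is a special edge $ab$ disjoint from the triangles. By Corollary \ref{C:realize} (c), if $K_i$ grows slowly enough then $\mu_i$ is asymptotically supported on microstates for $\mu$. Its atoms have mass at most $2^{-n}$, so $h_{\Sigma'}(X)\ge\log2$ along every subsequence.

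Pass to a subsequence along which the empirical distributions of $(u^{ab},\theta_a+\theta_b)$ converge, and let $(Y,\nu)$ be the limiting shift action. It has microstates by construction. The product of a strongly sofic action with an action having microstates again has microstates \cite[Theorem A]{Aus}, so $X\times Y$ has microstates.

Let $(u,\theta)$ be any microstate sequence for $Y$. The multiplier of $u$ equals $\omega+d_1\theta$ outside $o(n)$ points, so it has approximate class $1$. By Lemmas \ref{L:tight} and \ref{L:copy}, $u$ is a copy of an edge whose two labels are equal. This must be the special edge. In a microstate sequence for $X\times Y$, independence therefore prevents the $X$-coordinate from containing a copy of that edge. By Proposition \ref{P:classify}, along a subsequence the $X$-coordinate is within $o(n)$ of $\mathcal P^3$. Lemma \ref{L:upper} gives $\mathcal X\subseteq\Pi_{\Sigma'}(X\times Y)$. Since $\Pi_{\Sigma'}(X)\ne\mathcal X$, formula \eqref{E:product} fails.
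\end{proof}

\begin{proof}[Proof of Theorem \ref{T:depend}]
Let $\Sigma''$ be a diagonal approximation for graphs with no special edge. Then $X$ is strongly sofic, and $h_{\Sigma''}(X)=0$ by Proposition \ref{P:classify} and Lemma \ref{L:upper}. Rokhlin entropy bounds every sofic entropy from above, so $h^{\mathrm{Rok}}(X)\ge h_{\Sigma'}(X)\ge\log2$. By \cite[Theorem 8.1]{Bow}, taking the product with the Bernoulli $2$-shift adds $\log2$ to the entropy. This product has a finite generating partition. Its entropy is $\log2$ for $\Sigma''$ and at least $2\log2$ for $\Sigma'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:inner}]
Denote the two actions by $(X,\mathcal X,\mu)$ and $(Y,\mathcal Y,\nu)$. For an invariant sigma-algebra $\mathcal A$, write $\Pi(\mathcal A)$ for the outer Pinsker algebra of the corresponding factor, taken as a system on its own. This operation is monotone \cite[Proposition 2.12]{Hay}, and the factor has entropy at most $0$ exactly when $\Pi(\mathcal A)=\mathcal A$. So the ordinary Pinsker algebra $\mathcal W$ of $X\times Y$ is the largest fixed point of $\Pi$. It contains the ordinary Pinsker algebras of $X$ and $Y$.

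Let $\mathcal A$ be generated by the functions $x\mapsto\int f(x,y)g(y)\,d\nu(y)$, where $f\in L^2(\mathcal W)$ and $g\in L^2(Y)$. It is invariant, and it is the smallest sigma-algebra with $\mathcal W\subseteq\mathcal A\otimes\mathcal Y$. Define $\mathcal B\subseteq\mathcal Y$ symmetrically, so that $\mathcal W\subseteq\mathcal A\otimes\mathcal B$. Factors of strongly sofic actions are strongly sofic \cite[Theorem 1.2]{Hay}. So Hayes's product formula gives
\[\mathcal W=\Pi(\mathcal W)\subseteq\Pi(\mathcal A\otimes\mathcal B)=\Pi(\mathcal A)\otimes\Pi(\mathcal B).\]
By minimality, $\Pi(\mathcal A)=\mathcal A$ and $\Pi(\mathcal B)=\mathcal B$. Thus $\mathcal A$ and $\mathcal B$ lie in the ordinary Pinsker algebras of $X$ and $Y$, which proves the reverse inclusion.
\end{proof}

\end{document}
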